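\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\ls}{\lesssim}
\renewcommand{\d}{\,\mathrm d}

\title{The critical Sobolev regularity of the force\\ in the mean-field limit of Newtonian particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine, on the Sobolev scale, how rough a pair force may be for the mean-field limit of deterministic Newtonian particles with independent initial data. For every force in $H^{-\gamma}(\T^d)$ with $\gamma<\frac14$, we derive the Vlasov equation as long as its solution is smooth. The $N$-particle density stays comparable to the tensor product, and all marginals of order $o(N)$ converge in total variation. The exponent is optimal in every dimension $d\geq2$: we construct a continuous pair potential, smooth away from the origin and in $H^s$ for all $s<\frac34$, for which even the first marginal does not converge weakly to the Vlasov solution.
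\end{abstract}

\section{Introduction}
Let $N\geq2$ classical particles move on the torus $\T^d=\R^d/\mathbb Z^d$, $d\geq1$, under a pair force in mean-field scaling. Their phases $z_i=(x_i,v_i)\in\T^d\times\R^d$ obey
\begin{equation}\label{Newton}
\dot x_i=v_i\,,\qquad \dot v_i=\frac1{N-1}\sum_{j\neq i}K_N(x_i-x_j)\,.
\end{equation}
Here $K_N$ is a smooth approximation of a fixed force $K$, which may be a distribution. The approximation only serves to give a meaning to \eqref{Newton} and may be arbitrarily fine. We write $Z=(X,V)$ for the configuration, $F_N(t)$ for its density, and $F_{N,k}(t)$ for the $k$-particle marginal. If $F_N(0)=f_0^{\otimes N}$, one expects that $F_{N,k}(t)\approx f_t^{\otimes k}$, where $f$ solves the Vlasov equation
\begin{equation}\label{Vlasov}
Lf=0\,,\qquad L:=\partial_t+v\cdot\nabla_x+E\cdot\nabla_v\,,\qquad E:=K*\rho\,,\qquad \rho:=\int f\d v\,.
\end{equation}

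For smooth $f$, equation \eqref{Vlasov} makes sense for any distribution $K$. It is a long-standing question how much regularity of $K$ is needed to derive it. Square integrability is sufficient \cite{BDJ}. A natural guess for the threshold is $H^{-1/2}$, because this is the condition for the impulse collected along a straight line to have finite variance.

We show that the threshold is instead $H^{-1/4}$. If $K\in H^{-\gamma}$ with $\gamma<\frac14$, then
\begin{equation}\label{aim}
\sup_{t\leq T}\big\|F_{N,k}(t)-f_t^{\otimes k}\big\|_{L^1}\to0\qquad\text{whenever } k/N\to0
\end{equation}
(Theorem~\ref{thm:limit}). No sign, symmetry or pointwise bound is imposed on $K$. For $d\geq2$, there is a Hamiltonian system whose force belongs to $H^{-\gamma}$ for all $\gamma>\frac14$ and for which the limit fails (Theorem~\ref{thm:failure}). The endpoint $\gamma=\frac14$ remains open.

To prove \eqref{aim}, we follow the component of $K$ at frequency $R$ over times slightly shorter than $R^{-1/2}$. On such an interval we construct finitely many successive corrections to the mean-field trajectories, each more accurate than the previous one by a small power of $R$. Every correction is computed from a blurred copy of the configuration. Hence the true configuration is still random on the scale of the wavelength once the corrections are known, and the force averages out.

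The closest earlier result is due to Duerinckx and Jabin \cite{DJ}, who treat $K\in L^{2-\eta}_{\mathrm{loc}}$ for small $\eta>0$. For $d=3$ and without noise, their condition is $K\in L_{\mathrm{loc}}^{6/(3+2\gamma)}\subset H_{\mathrm{loc}}^{-\gamma}$ with $\gamma<(19-\sqrt{265})/16\approx0.17$; see the account in \cite{HL1}. Theorem~\ref{thm:limit} reaches the optimal Sobolev exponent and dispenses with integrability. On the other hand, we work on the torus and with strictly positive $f$, and we obtain no rate.

\bigskip
\noindent\textbf{Notation.}
Constants may depend on $d$, $T$, $\gamma$, $K$, $f$, and on a level $\lambda$ and a weight $\phi$ introduced below. They never depend on $N$, $K_N$ or a frequency. We write $A\ls B$ for $A\leq CB$. The symbol $|\cdot|$ denotes the Euclidean norm of a vector or tensor, \emph{without normalisation in $N$}, and $\|\cdot\|_q$ the $L^q$ norm of a random variable. We put $e_p(x):=\mathrm e^{2\pi\mathrm ip\cdot x}$. The frequencies $\mu,R$ run through $\{2,4,8,\dots\}$, and $\cB_\mu$ is the span of the $e_p$ with $\mu/2\leq|p|<\mu$.

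\section{Known results}
\subsection{Leading order: convergence of marginals}
For Lipschitz forces, the limit was proved by Braun and Hepp \cite{BH} and by Dobrushin \cite{Do}. Hauray and Jabin \cite{HJ} admitted singularities $|x|^{-\alpha}$ with $\alpha<1$, and Lazarovici and Pickl \cite{LP} treated the Coulomb force with an $N$-dependent cutoff. Recently, He and Lin \cite{HL1,HL2} reached the exact three-dimensional Coulomb and Newton forces for short times. These works compare trajectories and use bounds on $\nabla K$.

A second group of results requires no derivative of $K$. Jabin and Wang \cite{JW} covered bounded forces by means of relative entropy. Bresch, Duerinckx and Jabin \cite{BDJ} covered $K\in L^2_{\mathrm{loc}}$ by duality, and \cite{DJ} went beyond this by exploiting kinetic regularisation. Nam and Nguyen \cite{NN} treated odd forces with $|K(x)|\ls|x|^{-\alpha}$, $\alpha<\frac{d+1}2$, in the presence of a vanishing Brownian noise. Their range corresponds to $\gamma<\frac12$.

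\subsection{Next-to-leading order: the $N$-particle density}
Gaussian fluctuations around \eqref{Vlasov} were obtained in \cite{BH} for smooth forces and in \cite{DJ} for singular ones. Strong convergence of growing marginals was studied in \cite{Ng} under a square integrability condition. Our basic object is the logarithmic likelihood ratio along the trajectory,
$$\cL_t:=\log\frac{F_N(t,Z(t))}{f_t^{\otimes N}(Z(t))}\,,\qquad \sigma_\lambda:=\inf\{t:|\cL_t|\geq\lambda\}\,.$$
Its expectation is the relative entropy used in \cite{JW}. Define the force fluctuation $\Phi=(\Phi_i)_{i\leq N}$ and the approximation error by
$$\Phi_i(t,X):=\frac1{N-1}\sum_{j\neq i}\big(K_N(x_i-x_j)-K_N*\rho_t(x_i)\big)\,,\qquad r_N:=(K_N-K)*\rho\,,$$
so that $\dot v_i=E(t,x_i)+\Phi_i+r_N(t,x_i)$.

\begin{lem}\label{lem:L}
Let $f>0$ be a classical solution of \eqref{Vlasov} and $F_N(0)=f_0^{\otimes N}$. Then
\begin{equation}\label{Ldot}
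\cL_t=-\int_0^t\sum_i\nabla_v\log f_s(z_i)\cdot\big(\Phi_i+r_N(s,x_i)\big)\d s\,,
\end{equation}
and for every measurable $u\geq0$,
\begin{equation}\label{dom}
\E\big[1_{t\leq\sigma_\lambda}\,u(Z(t))\big]\leq \mathrm e^\lambda\int u\,f_t^{\otimes N}\,.
\end{equation}
\end{lem}
\begin{proof}
The flow preserves volume, so $F_N(t,Z(t))$ is constant. Together with $L\log f=0$, this gives \eqref{Ldot}. If $t\leq\sigma_\lambda$, then $Z(t)$ lies in the set where $F_N(t)\leq \mathrm e^\lambda f_t^{\otimes N}$, which gives \eqref{dom}.
\end{proof}

\section{Main results}
\subsection{Assumptions}
\begin{itemize}
\item[A1] \emph{Interaction.} Let $K\in H^{-\gamma}(\T^d;\R^d)$ with $\gamma=\frac14-2\kappa$ and $\kappa\in(0,\frac18)$. Let $K_N\in C^\infty(\T^d;\R^d)$ be any sequence with $\|K_N-K\|_{H^{-\gamma}}\leq N^{-2}$.
\item[A2] \emph{Vlasov solution.} Let $f_t>0$, $t\in[0,T]$, be probability densities which solve \eqref{Vlasov} classically. Assume that $f\ls\langle v\rangle^{-d-1}$ and that $\partial_z^\alpha\log f$ is bounded and continuous for every $\alpha\neq0$.
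\item[A3] \emph{Initial data.} Let $F_N(0)=f_0^{\otimes N}$.
\end{itemize}
By Sobolev embedding, A1 covers every $K\in L^p$ with $p>\frac{4d}{2d+1}$. It also covers the gradient of any potential in $H^s$, $s>\frac34$. It does not cover the three-dimensional Coulomb force.

The bounds in A2 propagate from $f_0$ as long as $E$ is smooth. They hold initially for $f_0=\exp(-\langle v\rangle+a)$ with $a\in C_b^\infty$, the space of functions whose derivatives of all orders are bounded. Conversely, A2 implies that all spatial derivatives of $\rho$ and $E$ are bounded. Hence the characteristics $\bar z=(\bar x,\bar v)$ of $L$ have bounded derivatives of every positive order in their starting point. After an elapsed time $t$,
\begin{equation}\label{twist}
\nabla_x\bar x=\mathrm{Id}+O(t^2)\,,\qquad t^{-1}\nabla_v\bar x=\mathrm{Id}+O(t^2)\qquad\text{in } C_b^\infty\,.
\end{equation}

\subsection{Control of the high frequencies of the force}
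Let $K_{N,\mu}$ be the projection of $K_N$ onto $\cB_\mu$, so that $\|K_{N,\mu}\|_{L^2}\ls\mu^\gamma$. The zero mode does not contribute to $\Phi$, and we write $\Phi=\sum_\mu\Phi^\mu$ accordingly.

\begin{definition}
A \emph{weight} is a function $\phi(t,z)$ such that $L\phi$ and all $\partial_z^\alpha\phi$, $|\alpha|\geq0$, are bounded and continuous. A \emph{statistic at frequency $\mu$} is a function
$$S(t,Z,Y):=\frac1{N-1}\sum_{i\neq j}c_i\,\phi(t,z_i)\Big(G(x_i+y_i-x_j-y_j)-G*\rho_t(x_i+y_i)\Big)\,,\qquad Y\in\R^{dN},$$
where $\phi$ is a weight, $G$ is a component of $K_{N,\mu}$, and one of the following holds:
\begin{itemize}
\item[(V)] $(c_i)$ is the standard basis of $\R^N$;
\item[(S)] $c_i=1$ for all $i$, and $\int\phi f\d v=0$.
\end{itemize}
\end{definition}
The $d$ components of $\Phi^\mu(t,X+Y)$ are of type (V). The frequency components of \eqref{Ldot} are sums of statistics of type (S), because $L\nabla_v\log f=-\nabla_x\log f$. Our main estimate is the following.

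\begin{prop}\label{prop:main}
Assume \emph{A1--A3}, fix $\lambda\geq1$, and let $S$ be a statistic at frequency $R$. For every interval $I\subset[0,T]$,
$$\E\sup_{J\subset I\cap[0,\sigma_\lambda]}\Big|\int_JS(t,Z(t),0)\d t\Big|\ls|I|^{\frac12}R^{-\frac14-\kappa}+|I|R^{-\kappa}\,,$$
where $J$ runs through intervals. The same constant works if the system is started at any $s\in[0,T]$ from $f_s^{\otimes N}$.
\end{prop}
The proof is given in Section~\ref{sec:prop}.

\subsection{The mean-field limit and its breakdown}
Let us first explain the exponent. Along a typical straight line, the component at frequency $R$ transfers the impulse $\ell^{1/2}R^{\gamma-1/2}$ in time $\ell$. The resulting displacement reaches the wavelength $R^{-1}$ at $\ell=R^{-(1+2\gamma)/3}$. After this time, nothing prevents the trajectory from locking onto the phase of the force. Consecutive impulses may then add up coherently, to a total of
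$$\ell^{-1/2}R^{\gamma-1/2}=R^{(4\gamma-1)/3}$$
per unit time. The number $\frac14$ also occurs in the averaging lemma of DiPerna and Lions \cite{DL}. One derivative higher, Champagnat and Jabin \cite{CJ} obtained well-posedness of Newton's equation for bounded forces in $H^{3/4}$.

To state the first theorem, define $\xi_t(\psi):=N^{-1/2}\sum_i\big(\psi(z_i(t))-\int\psi f_t\big)$. The adjoint linearised Vlasov equation is
\begin{equation}\label{adjoint}
L\psi_s=-\cK j_s\,,\qquad j_s:=\int f_s\nabla_v\psi_s\d v\,,\qquad \cK j(x'):=\int K(x-x')\cdot j(x)\d x\,.
\end{equation}

\begin{thm}\label{thm:limit}
Let $d\geq1$ and assume \emph{A1--A3}.
\begin{itemize}
\item[(a)] $\displaystyle\lim_{\lambda\to\infty}\limsup_{N\to\infty}\PP\Big(\sup_{t\leq T}|\cL_t|\geq\lambda\Big)=0$.
\item[(b)] The convergence \eqref{aim} holds.
\item[(c)] Let $t\leq T$ and $\psi\in C_b^\infty$, and let $(\psi_s)_{s\leq t}$ solve \eqref{adjoint} with $\psi_t=\psi$. Then $\xi_t(\psi)-\xi_0(\psi_0)\to0$ in probability. In particular, the fluctuations are asymptotically Gaussian.
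\end{itemize}
\end{thm}

Suppose that $K$ is smooth away from the origin and that its dynamics is almost surely global and free of collisions. For fixed $N$, the trajectories of the mollified forces then converge to the exact ones. Since A1 allows arbitrarily fine mollifications, (a) and (c) also hold with $K_N=K$. So does (b), which is deduced from (a) alone.

The locking described above does occur.

\begin{thm}\label{thm:failure}
Let $d\geq2$. There are an even potential
$$U\in C(\T^d)\cap C^\infty(\T^d\setminus\{0\})\cap\bigcap_{s<3/4}H^s(\T^d)$$
and a stationary solution $f=f(v)$ satisfying \emph{A2} with the following property. For $K_N=K=-\nabla U$ and $F_N(0)=f^{\otimes N}$, the system \eqref{Newton} almost surely has a global solution without collisions, but there is no $T>0$ for which $F_{N,1}$ converges weakly to $f$ on $[0,T]\times\T^d\times\R^d$.
\end{thm}
The force in Theorem~\ref{thm:failure} is not integrable at the origin. The theorem therefore does not determine the optimal Lebesgue exponent, nor does it concern power laws.

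\section{Proofs}
\subsection{Preliminaries}\label{sec:prelim}
For an absolutely continuous curve $y$ on $J=[t_1,t_2]$, Fubini's theorem gives
\begin{equation}\label{Young}
\int_JH(t,y(t))\d t=\int_JH(t,y(t_1))\d t+\int_J\Big(\int_r^{t_2}\nabla H(t,y(r))\d t\Big)\dot y(r)\d r\,.
\end{equation}
On the right, $H$ is integrated in time only at frozen values of $y$. This is an elementary case of the averaged field method of Catellier and Gubinelli \cite{CG}. To take suprema over these values, we use Sobolev's inequality on a ball $Q\subset\R^m$ of radius comparable to $\mu^{-1}$:
\begin{equation}\label{Sob}
\sup_Q|a|^2\ls\sum_{|\alpha|\leq m}\mu^{-2|\alpha|}\frac1{|Q|}\int_Q|\partial^\alpha a|^2\,,\qquad m\in\{d,2d\}\,.
\end{equation}
Given $\mu$, we call a random curve $\Gamma$ in $\T^d$ \emph{$A$-averaging on $I$} if
$$\E\Big|\int_JG(\Gamma(t))\d t\Big|^2\leq A|J|\,\|G\|_{L^2}^2\qquad\text{for all intervals }J\subset I\text{ and all }G\in\cB_\mu\,.$$

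\begin{lem}\label{lem:pert}
Let $\Gamma$ be $A$-averaging on $I$. Let $y$ and $a$ be random functions, which may depend on $\Gamma$ in any way, such that
$$\sup_I|y|^2+|I|\int_I|\dot y|^2\ls\mu^{-2}\,,\qquad\sup_I|a|^2+|I|\int_I|\dot a|^2\ls1\,.$$
Then $\E|\int_Ja\,G(\Gamma+y)\d t|^2\ls A|J|\,\|G\|_{L^2}^2$ for all $J\subset I$ and $G\in\cB_\mu$.
\end{lem}
\begin{proof}
The space $\cB_\mu$ is invariant under translations and derivatives. By \eqref{Sob},
$$\E\sup_{|y|\leq C/\mu}\Big|\int_r^{t_2}\nabla^qG(\Gamma(t)+y)\d t\Big|^2\ls\mu^{2q}A|J|\,\|G\|_{L^2}^2\,,\qquad q=0,1\,,\quad r\in J\,.$$
Apply \eqref{Young} to $H(t,(y,a))=aG(\Gamma(t)+y)$ and use the Cauchy--Schwarz inequality in $r$.
\end{proof}

For the rest of this subsection, fix $R\geq R_0$, where $R_0$ is a large constant. Put
$$b:=R^{\kappa/3}\,,\qquad\tau:=b^{-1}R^{-1/2}\,,$$
and fix an interval $I$ of length $\ell\in[R^{-1},\tau]$. We shift time so that $I=[0,\ell]$. Let $Z$ have the product law $f_0^{\otimes N}$ belonging to the left endpoint, and let $\bar Z(t)$ consist of the characteristics issued from $Z$. For curves with $Y(0)=0$ we use the norm
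$$\|Y\|:=\Big(\ell\int_I|\dot Y|^2\d t\Big)^{1/2}\,,\qquad\text{so that}\quad\sup|Y|\leq\int_I|\dot Y|\leq\|Y\|\leq\ell\sup|\dot Y|\,.$$
Introduce the scales
$$\eta_k:=b^{-k}\,,\qquad h_k:=\ell\eta_k\,,\qquad\delta_k:=b^{-1}\sqrt{h_k/R}\,,\qquad n_*:=\max\{k\geq0:h_k\geq R^{-1}\}\,.$$
Then $n_*\leq3/\kappa$, $\delta_k\leq h_k$ for $k\leq n_*$, and $\delta_{n_*+1}\leq R^{-1}$.

Let $B_i,B_i'$ be independent Brownian motions in $\R^d$, independent of $Z$. The blurred configurations are
$$\zeta_i^k:=z_i+g_i^k\,,\qquad g_i^k:=\big(\ell B_i(\eta_k^2),B_i'(\eta_k^2)\big)\,,\qquad1\leq k\leq n_*\,.$$
Let $\cF_k$ be generated by $\zeta^1,\dots,\zeta^k$, and let $\cF_0$ be trivial. Given $\cF_k$, the $g_i^k$ are independent, with densities on $\R^{2d}$ proportional to
\begin{equation}\label{cond}
f_0(\zeta_i^k-g)\exp\Big(-\frac{|g_x|^2}{2h_k^2}-\frac{|g_v|^2}{2\eta_k^2}\Big)\,.
\end{equation}
Since $\log f_0$ is Lipschitz, each of these densities is at most a constant times a Gaussian density of widths $(2h_k,2\eta_k)$. The same bound holds for the conditional density of $g_i^k-g_i^{k+1}$, because the density of $\zeta_i^{k+1}$ also has a Lipschitz logarithm. Moreover, $\nabla^2\log f_0$ is bounded and $b$ is large, so the Brascamp--Lieb inequality \cite{BL} gives
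\begin{equation}\label{Poincare}
\operatorname{Var}\big(u(Z)\,\big|\,\cF_k\big)\leq2\,\E\big[h_k^2|\nabla_Xu|^2+\eta_k^2|\nabla_Vu|^2\,\big|\,\cF_k\big]\,.
\end{equation}

\begin{definition}
A \emph{predictor} is a sum $D=\sum_{k=1}^{n_*}D_k$ of random curves in $\R^{dN}$ starting at $0$, where $D_k$ is $\cF_k$-measurable and $\|D_k\|\leq\delta_k$. For $\mu\leq R$, let $n$ be the largest $k\geq1$ with $\mu h_k\geq b$, or $n=0$ if there is none. We put $D':=\sum_{k\leq n}D_k$.
\end{definition}
Since $\mu h_{n+1}<b$ and $b$ is large, we have $\|D-D'\|\leq\mu^{-1}$ and $\|D'\|\leq1$.

\begin{lem}\label{lem:pair}
Let $D$ be a predictor, $\phi$ a weight, $\mu\leq R$ and $G\in\cB_\mu$. For $i\neq j$ and $J\subset I$,
$$\E\Big|\int_J\phi(t,\bar z_i)\,G\big(\bar x_i+D_i'-\bar x_j-D_j'\big)\d t\Big|^2\ls\frac{|J|}\mu\|G\|_{L^2}^2\,.$$
\end{lem}
\begin{proof}
Put $(x,u):=z_i-z_j$, $(x^k,u^k):=\zeta_i^k-\zeta_j^k$ and $d_k:=D_{k,i}-D_{k,j}$. The curve $\bar x_i-\bar x_j-x-tu$ has norm $\ls\ell^2\leq\mu^{-1}$, and $t\mapsto\phi(t,\bar z_i(t))$ is bounded and Lipschitz. By Lemma~\ref{lem:pert}, it suffices to show that $\Gamma:=x+tu+\sum_{k\leq n}d_k$ is $C/\mu$-averaging.

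Choose a probability density $\omega$ on $\R^d$ which is comparable to $\langle\cdot\rangle^{-d-1}$ and whose Fourier transform is supported in the unit ball. For instance, convolve $\langle\cdot\rangle^{-d-1}$ with a non-negative band-limited Schwartz function and normalise. Let $w,w'$ have density $\omega$ and let $x^0$ be uniform on $\T^d$, all independent of each other and of the previous variables. Define
$$\Gamma_0(t):=x^0+tw'\,,\qquad\Gamma_k(t):=x^k+h_kw+t(u^k+\eta_kw')+\sum_{l\leq k}d_l(t)\,,$$
and let $A_k$ be the best averaging constant of $\Gamma_k$ on $I$. The law of $\Gamma$ is at most a constant times that of $\Gamma_n$. This follows from \eqref{cond} if $n\geq1$, and from the decay of $f$ if $n=0$. Furthermore,
$$\E\Big|\int_JG(\Gamma_0)\d t\Big|^2=\sum_p|\hat G(p)|^2\iint_{J^2}\hat\omega((t'-t)p)\d t\d t'\ls\frac{|J|}\mu\|G\|_{L^2}^2\,.$$
Since $n\leq3/\kappa$, it remains to prove that $A_k\ls A_{k-1}$.

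Expand $G(\Gamma_k(t))\overline{G(\Gamma_k(t'))}$ in modes $p,p'$ and average over $w,w'$. A term survives only if $|p-p'|\leq h_k^{-1}$ and $|tp-t'p'|\leq\eta_k^{-1}$. As $t'\leq\ell=h_k/\eta_k$, this forces $|t-t'|\leq4/(\mu\eta_k)$. Cut $J$ into consecutive pieces of this length, the last one possibly shorter. Integrals over non-adjacent pieces are orthogonal. At the cost of a factor $3$, we may thus assume that $J=[t_1,t_2]$ is a single piece. Then
$$|J|\int_J|\dot d_k|^2\ls\frac{\delta_k^2}{\mu h_k}\leq\mu^{-2}\,.$$
By Lemma~\ref{lem:pert} on $J$, it suffices to bound the averaging constant of the curve in which $d_k$ is replaced by $d_k(t_1)$. This vector is independent of $w$ and has length at most $2h_k$. It can therefore be absorbed into $h_kw$, which changes the density $\omega$ by a bounded factor. The remaining curve is
$$x^k+h_kw+t(u^k+\eta_kw')+\sum_{l<k}d_l(t)\,.$$
Given $\cF_{k-1}$, its law is at most a constant times that of $\Gamma_{k-1}$. Indeed, we use the Gaussian bound on $g^{k-1}-g^k$ if $k\geq2$ and the decay of $f$ if $k=1$, together with the fact that the convolution of $\omega$ with a narrower copy of itself is $\ls\omega$.
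\end{proof}

Next we sum over the pairs, uniformly over small perturbations of the whole configuration.

\begin{lem}\label{lem:sum}
Let $D$ be a predictor and $S$ a statistic at frequency $\mu\leq R$. There is a random variable $\cM$ with $\|\cM\|_2\ls b\,\ell^{1/2}\mu^{\gamma-1/2}$ such that
$$\Big|\int_J\nabla_Y^qS\big(t,\bar Z(t),D(t)+Y(t)\big)\d t\Big|\leq\mu^q\cM\,,\qquad q=0,1\,,$$
simultaneously for all intervals $J\subset I$ and all curves $Y$ with $\|Y\|\leq\mu^{-1}$.
\end{lem}
\begin{proof}
For constant $Y\in\R^{dN}$, write
$$\cA(J,Y):=\int_JS(t,\bar Z,D'+Y)\d t=\frac1{N-1}\sum_{i\neq j}c_i\,a_{ij}(y_i,y_j)\,,$$
and put $\mathfrak a:=(|J|/\mu)^{1/2}\|G\|_{L^2}$.

\emph{Step 1: Fixed arguments.} Let $\partial$ denote any derivative in the first argument of $a_{ij}$, and $\partial'$ any derivative of positive order in the second. Each is divided by $\mu$ to the power of its order. We claim that, for fixed $y,y'$,
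\begin{align}
\|\partial\partial'a_{ij}(y,y')\|_2&\ls\mathfrak a\,,&\Big\|\sum_{j:\,j\neq i}\partial a_{ij}(y,0)\Big\|_2&\ls\sqrt N\,\mathfrak a\,,\label{E12}\\
\Big\|\sum_{i:\,i\neq j}c_i\partial'a_{ij}(0,y')\Big\|_2&\ls\sqrt N\,\mathfrak a\,,&\Big\|\sum_{i\neq j}c_ia_{ij}(0,0)\Big\|_2&\ls N\mathfrak a\,.\label{E34}
\end{align}
The first bound is Lemma~\ref{lem:pair}, since $\partial'$ removes the term $G*\rho$. For the others we use a conditional Hoeffding decomposition. Let $P_i$ integrate $z_i$ against its conditional law given $\cF_n$. For fixed $t$ and a mode $p$ of $G$, put
$$\alpha_i:=\phi(t,\bar z_i)\,e_p(\bar x_i+D_i')\,,\qquad\beta_j:=e_{-p}(\bar x_j+D_j')-\hat\rho_t(p)\,,$$
so that $a_{ij}(y,0)=\int_J\sum_p\hat G(p)e_p(y)\alpha_i\beta_j\d t$. For every $M$ we have
\begin{equation}\label{tiny}
|P_j\beta_j|\leq C_MR^{-M}\,,\qquad\Big\|\sum_jP_j\beta_j\Big\|_4\leq C_MR^{-M}\sqrt N\,,
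\end{equation}
and in case (S) the same bounds hold for $P_i\alpha_i$. If $n=0$, these quantities vanish. If $n\geq1$, integrate by parts in $g_x$ against \eqref{cond}, using \eqref{twist}. Each integration gains a factor $(\mu h_n)^{-1}\leq b^{-1}$. Hence $\pi_j:=P_je_{-p}(\bar x_j)$ is smaller than any power of $R^{-1}$. The $\pi_j$ are independent with mean $\hat\rho_t(p)$, and
$$P_j\beta_j=\big(\pi_j-\hat\rho_t(p)\big)+\pi_j\big(e_{-p}(D_j')-1\big)\,,\qquad\sum_j|D_j'|\leq\sqrt N\,.$$
This proves \eqref{tiny}. The argument for $\alpha_i$ is the same, since $\phi(t,\bar z_i)e_p(\bar x_i)$ has mean zero in case (S).

The variables $(1-P_j)\partial a_{ij}(y,0)$ are orthogonal for different $j$. They have norm $\ls\mathfrak a$ by Lemma~\ref{lem:pair}, as $1-P_j$ is a contraction which removes the term $G*\rho$. By \eqref{tiny} and $\sum_p|\hat G(p)|\ls R^{d/2}\|G\|_{L^2}$, the sum of the $P_j\partial a_{ij}(y,0)$ has norm $\ls\sqrt N|J|R^{-1}\|G\|_{L^2}$. This proves \eqref{E12}.

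In case (V), \eqref{E34} follows from \eqref{E12} by Pythagoras. In case (S), the first bound in \eqref{E34} is proved in the way just described, with $P_i$ in place of $P_j$. For the second, the variables $(1-P_i)(1-P_j)a_{ij}(0,0)$ have norm $\ls\mathfrak a$ and are orthogonal for different sets $\{i,j\}$. For each $t$ and $p$, the remainder is
$$\sum_{i\neq j}\Big((P_i\alpha_i)\beta_j+(\alpha_i-P_i\alpha_i)P_j\beta_j\Big)\,.$$
After adding the diagonal, this is a sum of two products of sums. In each product, one factor obeys \eqref{tiny}, and the other has $L^4$ norm $\ls\sqrt N$ by conditional independence and \eqref{tiny}. The remainder therefore has $L^2$ norm at most $C_MR^{-M}N$, and \eqref{E34} follows.

\emph{Step 2: The supremum over $Y$.} Define
$$m(J):=\sup_{|Y|\leq2/\mu}\sum_{q=0}^2\mu^{-q}|\nabla_Y^q\cA(J,Y)|\,.$$
Let $m_{ij}$ be the supremum of all $|\partial\partial'a_{ij}|+|\partial\partial'a_{ji}|$ of order at most $3$ over $|y|,|y'|\leq2/\mu$. By \eqref{Sob} and \eqref{E12}, $\|m_{ij}\|_2\ls\mathfrak a$. Up to a constant, $m_{ij}/N$ bounds the entries of $\mu^{-2}\nabla^2\cA$ with two different labels $i,j$. The entries of $\mu^{-q}\nabla^q\cA$, $q=1,2$, with a single label $l$ have the form
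$$\frac1{N-1}\Big(c_l\sum_{j\neq l}\partial a_{lj}(y_l,y_j)+\sum_{i\neq l}c_i\,\partial'a_{il}(y_i,y_l)\Big)\,.$$
Replacing $y_j$ and $y_i$ by $0$ changes the bracket by at most
$$C\mu\sum_j|y_j|\,m_{lj}\ls\Big(\sum_jm_{lj}^2\Big)^{1/2}.$$
The resulting expression depends only on $y_l$. Its supremum has norm $\ls\sqrt N\mathfrak a$ by \eqref{Sob}, \eqref{E12} and \eqref{E34}. Summing the squares over the labels bounds the terms $q=1,2$. The term $q=0$ follows from the term $q=1$ and \eqref{E34}. Thus $\|m(J)\|_2\ls\mathfrak a$. If the trivial bound $|J|^2\|G\|_{L^\infty}^2$ is used in place of Lemma~\ref{lem:pair}, the same argument gives $\|m(J)\|_2\ls|J|R^{d/2}\|G\|_{L^2}$.

\emph{Step 3: The supremum over $J$.} We use the Rademacher--Menshov argument. The function $m$ is subadditive, and every $J$ is, up to endpoints, a union of dyadic subintervals of $I$ with at most two from each generation. Therefore
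$$\Big\|\sup_Jm(J)\Big\|_2\ls\|G\|_{L^2}\sum_{g\geq0}\min\big\{\ell/\mu,\,2^{-g}\ell^2R^d\big\}^{1/2}\ls(\log R)\,\ell^{1/2}\mu^{\gamma-1/2}\,.$$
Finally, apply \eqref{Young} to the curve $D-D'+Y$, whose norm is at most $2/\mu$. This gives the lemma with $\cM=3\sup_Jm(J)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}\label{sec:prop}
Write $\sigma=\sigma_\lambda$, and denote the supremum in the proposition by $o_S(I)$. Let $o_\mu(I)$ be the corresponding quantity for $\Phi^\mu$. Under $f_t^{\otimes N}$, the summands of $S(t,Z,0)$ are orthogonal for different sets $\{i,j\}$. By \eqref{dom},
\begin{equation}\label{static}
\Big\|\int_{I\cap[0,\sigma]}|S(t,Z(t),0)|\d t\Big\|_2\ls|I|\,\|K_{N,R}\|_{L^2}\ls|I|R^\gamma\,.
\end{equation}
This proves the proposition if $R\leq R_0$ or $|I|<2/R$. Let $B$ be the smallest number such that
\begin{equation}\label{B}
\E\,o_\mu(I)\leq B\big(|I|^{\frac12}\mu^{-\frac14-\kappa}+|I|\mu^{-\kappa}\big)\qquad\text{for all }\mu\text{ and }I\,.
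\end{equation}
It is finite by \eqref{static}, since $K_N$ is smooth. We shall prove the proposition with the constant $C\sqrt{1+B}$. Applied to $\Phi^R$, this gives $B\ls\sqrt{1+B}$, hence $B\ls1$.

\medskip
\emph{Step 1: Construction of a predictor.} We work in the setting of Section~\ref{sec:prelim}. For a curve $Y$, define the impulse
$$\cI_\mu[Y](t):=\int_0^t\Phi^\mu\big(s,\bar X(s)+Y(s)\big)\d s\,.$$
Put $D^{(0)}:=0$. For $1\leq k\leq n_*$, let $\widetilde D^{(k)}$ start at $0$ and solve
$$\tfrac{\mathrm d}{\mathrm dt}\widetilde D^{(k)}=\sum_{\mu\leq1/h_k}\E\big[\cI_\mu[D^{(k-1)}]\,\big|\,\cF_k\big]\,.$$
Let $D_k$ be the curve $\widetilde D^{(k)}-D^{(k-1)}$, frozen from the first time $t$ at which $\ell\int_0^t|\dot D_k|^2=\delta_k^2$. Put $D^{(k)}:=D^{(k-1)}+D_k$. Every $D^{(k)}$ is a predictor.

Let $\cM_{\mu,k}$ be the variable of Lemma~\ref{lem:sum} for $\Phi^\mu$ and $D^{(k-1)}$. Differentiate $\cI_\mu[D^{(k-1)}](t)$ with respect to $Z$, keeping $D^{(k-1)}$ fixed. This produces $\nabla_Y\Phi^\mu$ multiplied by the block diagonal matrices $(\nabla_x\bar x_i(s))_i$ or $(\nabla_v\bar x_i(s))_i$. In operator norm, the first has size and total variation $\ls1$ on $I$, and the second $\ls\ell$. Integration by parts in $s$ yields
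$$|\nabla_X\cI_\mu|+\ell^{-1}|\nabla_V\cI_\mu|\ls\mu\cM_{\mu,k}\,.$$
By \eqref{Poincare}, the variable
$$\Delta_{\mu,k}:=\Big(\ell\int_I\big|\cI_\mu[D^{(k-1)}]-\E\big[\cI_\mu[D^{(k-1)}]\,\big|\,\cF_k\big]\big|^2\d t\Big)^{1/2}$$
satisfies $\|\Delta_{\mu,k}\|_2\ls\ell h_k\mu\|\cM_{\mu,k}\|_2$. Define
$$\Xi_I:=\sum_{k=1}^{n_*}\sqrt{R/h_k}\sum_{\mu\leq1/h_k}\big(\ell h_k\mu\,\cM_{\mu,k}+\Delta_{\mu,k}\big)\,.$$
Since $\gamma<\frac14$, $h_k\geq R^{-1}$ and $\ell R^{1/2}\leq1$,
\begin{equation}\label{Xi}
\|\Xi_I\|_2\ls b\,\ell^{3/2}R^{1/2}\sum_kh_k^{-1/4}\ls b\,\ell R^{1/2}\,.
\end{equation}
Finally, let $\cM_I$ be the variable of Lemma~\ref{lem:sum} for $S$ and $D^{(n_*)}$.

\medskip
\emph{Step 2: Comparison with the true trajectory.} The objects of Step 1 are fixed measurable functions of $Z$ and the Brownian motions. We now evaluate them at the true configuration at the left endpoint of $I$. If $\sigma$ precedes this endpoint, we set $\Xi_I=\cM_I=0$. By \eqref{dom}, their $L^2$ bounds remain valid. Put
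$$\Theta_I:=\ell R^{1/2}\sum_\mu\big(\ell^{-1/2}+\min\{\mu,R\}^{1/2}\big)\,o_\mu(I)\,,$$
and call $I$ \emph{good} if $\Theta_I+\Xi_I\leq b^{-2}$. By \eqref{B},
$$\E\,\Theta_I\ls B\ell R^{1/2}\big(1+\ell^{1/2}R^{1/4}+\ell R^{1/2}\big)\ls B\ell R^{1/2}\,.$$
Together with \eqref{Xi}, this gives
\begin{equation}\label{bad}
\PP(I\text{ is not good})\ls(1+B)\,b^3\ell R^{1/2}\,.
\end{equation}

Let $I$ be good. In the rest of this step, all curves are frozen at time $\sigma$. The true deviation $D^*:=X-\bar X$, lifted to $\R^{dN}$, satisfies
$$\dot D^*=\sum_\mu\cI_\mu[D^*]+O\big(\ell(1+\sup|D^*|)\big)\,,\qquad|\cI_\mu[D^*]|\leq o_\mu(I)\,,$$
because $E$ is Lipschitz and $|r_N|\ls N^{-2}$. As $\ell$ is small, it follows that
\begin{equation}\label{Dstar}
\sup|\dot D^*|\ls\sum_\mu o_\mu(I)+\ell\ls b^{-2}(\ell R)^{-1/2}\,.
\end{equation}
We claim that
\begin{equation}\label{approx}
\|D^*-D^{(k)}\|\leq\tfrac12\delta_{k+1}=\tfrac12b^{-3/2}\sqrt{h_k/R}\,,\qquad0\leq k\leq n_*\,.
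\end{equation}
For $k=0$, this follows from \eqref{Dstar} since $b$ is large. Assume it for $k-1$, and put $H:=D^*-D^{(k-1)}$. For $\mu\leq1/h_k$ we have $\|H\|\leq h_k\leq\mu^{-1}$. Hence Lemma~\ref{lem:sum} bounds the innermost integral in
$$\cI_\mu[D^*](t)-\cI_\mu[D^{(k-1)}](t)=\int_0^1\!\!\int_0^t\Big(\int_r^t\nabla\Phi^\mu\big(s,\bar X+D^{(k-1)}+\theta H\big)\d s\Big)\dot H(r)\d r\d\theta\,,$$
and the difference is at most $\mu h_k\cM_{\mu,k}$. Consequently,
\begin{align*}
\|D^*-\widetilde D^{(k)}\|&\leq\sum_{\mu\leq1/h_k}\big(\ell h_k\mu\,\cM_{\mu,k}+\Delta_{\mu,k}\big)+\ell\sum_{\mu>1/h_k}o_\mu(I)+C\ell^2\\
&\leq(\Xi_I+\Theta_I)\sqrt{h_k/R}+Cb^{-2}R^{-1}\ls b^{-2}\sqrt{h_k/R}\,.
\end{align*}
For large $b$, this is at most $\frac12\delta_{k+1}$. In particular, $\|\widetilde D^{(k)}-D^{(k-1)}\|<\delta_k$. Thus $D_k$ is not frozen before $\sigma$, and \eqref{approx} follows.

For $k=n_*$ we obtain $\|D^*-D^{(n_*)}\|\leq R^{-1}$. Hence $\cM_I$ bounds the integrals of $S(t,\bar Z,D^*)$ before $\sigma$. This function differs from $S(t,Z,0)$ only in the argument of the weight. By \eqref{Dstar}, the difference is $\ls|Z-\bar Z|\,|\Phi^R|\ls(\ell R)^{-1/2}|\Phi^R|$. In view of \eqref{static}, we have shown that
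\begin{equation}\label{good}
o_S(I)\leq\cM_I'\ \text{ if $I$ is good}\,,\qquad\|\cM_I'\|_2\ls b\,\ell^{1/2}R^{\gamma-1/2}\,,
\end{equation}
where $\cM_I':=\cM_I+C(\ell R)^{-1/2}\int_I1_{t\leq\sigma}|\Phi^R(t,X(t))|\d t$. Intervals of length $\ell\in[R^{-1},2R^{-1})$ are declared to be always good. For them, \eqref{good} holds with $\cM_I':=o_S(I)$ by \eqref{static}.

\medskip
\emph{Step 3: Summation.} Let $I_0$ have length $\ell_0\in[R^{-1},\tau]$. Bisect it until all pieces are good. Then
$$o_S(I_0)\leq\cM_{I_0}'+\sum_I\cM_I'\,1_{\{\text{the parent of $I$ is not good}\}}\,,$$
where $I$ runs through the proper dyadic subintervals of length at least $R^{-1}$. By \eqref{bad}, \eqref{good} and the Cauchy--Schwarz inequality, the generation of length $\ell$ has expectation
$$\ls\frac{\ell_0}\ell\cdot b\,\ell^{1/2}R^{\gamma-1/2}\cdot\big((1+B)b^3\ell R^{1/2}\big)^{1/2}=\sqrt{1+B}\;b^{5/2}\ell_0R^{\gamma-1/4}\,.$$
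There are $\ls\log R\ls b^{1/2}$ generations. Since $b^3=R^\kappa$ and $\gamma=\frac14-2\kappa$,
$$\E\,o_S(I_0)\ls b\,\ell_0^{1/2}R^{-\frac14-2\kappa}+\sqrt{1+B}\;\ell_0R^{-\kappa}\,.$$
A longer interval is cut into pieces of length comparable to $\tau$. On these, the first term is dominated by the second. This proves the estimate with constant $C\sqrt{1+B}$. All constants depend on $f$ only through the bounds in A2, so they do not depend on the starting time.\qed

\subsection{Proof of Theorem~\ref{thm:limit}}
The constant in Proposition~\ref{prop:main} depends on $\lambda$. To remove the stopping time, we identify the limit of the low frequencies.

\begin{lem}\label{lem:lin}
Let $t\leq T$ and $\psi\in C_b^\infty$. Then \eqref{adjoint} has a unique solution on $[0,t]$ with $\psi_t=\psi$ which is bounded in $C_b^\infty$. The bounds are uniform in $t$ and for $\psi$ in bounded sets. For each $\lambda$,
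$$\E\big[1_{t\leq\sigma_\lambda}|\xi_t(\psi)-\xi_0(\psi_0)|\big]\to0\,.$$
\end{lem}
\begin{proof}
It suffices to solve the equation on intervals of a fixed small length. Let $\bar z(r)$ be the characteristic through $z$ at time $s$. Then \eqref{adjoint} reads
$$\psi_s(z)=\psi(\bar z(t))+\int_s^t\cK j_r(\bar x(r))\d r\,.$$
Integrating against $-\nabla_vf_s$, we obtain a closed equation
$$j_s=j_s^0-\int_s^tT_{s,r}\cK j_r\d r\,,\qquad T_{s,r}G(x):=\int\nabla_vf_s(x,v)\,G(\bar x(r))\d v\,,$$
with a smooth source $j^0$. By \eqref{twist}, the map $x\mapsto\bar x(r)$ is a diffeomorphism for each $v$, so $T_{s,r}$ is bounded on every $H^m$, $m\geq0$. Also by \eqref{twist}, an $x$-derivative of $G(\bar x(r))$ is $(r-s)^{-1}$ times a combination of its $v$-derivatives with coefficients in $C_b^\infty$. Integration by parts in $v$ shows that $T_{s,r}:H^m\to H^{m+1}$ has norm at most $C_m(r-s)^{-1}$. Since $|\hat K(p)|\ls\langle p\rangle^{1/2}$, interpolation bounds the norm of $T_{s,r}\cK$ on $H^m$, $m\geq1$, by $C_m(r-s)^{-1/2}$. Hence the Volterra equation has a unique bounded solution in every $H^m$.

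Now $L\nabla_v\psi_s=-\nabla_x\psi_s$, so the components of $\nabla_v\psi_s$ are weights. We have
$$\tfrac{\mathrm d}{\mathrm ds}\xi_s(\psi_s)=N^{-1/2}\sum_i\nabla_v\psi_s(z_i)\cdot\Phi_i-\xi_s(\cK j_s)+O(N^{-3/2})\,.$$
Split both terms at frequency $R$. The contribution of a mode $p$ to the first term is
$$\hat K_N(p)\cdot\frac1{\sqrt N(N-1)}\sum_{i\neq l}\nabla_v\psi_s(z_i)e_p(x_i)\big(e_{-p}(x_l)-\hat\rho_s(p)\big)\,.$$
In $L^2(f_s^{\otimes N})$, this differs by $O(N^{-1/2})$ from $\hat K(p)\cdot(\int j_se_p)\,\xi_s(e_{-p})$, which is the contribution of $p$ to $\xi_s(\cK j_s)$. By \eqref{dom}, the modes $|p|<R$ thus cancel as $N\to\infty$. After integration in time, the other modes contribute $O(R^{-\kappa})$ in $L^1$. For the first term this is Proposition~\ref{prop:main} in case (V), and for the second it follows from the smoothness of $\cK j_s$. Let $N\to\infty$ and then $R\to\infty$.
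\end{proof}

\noindent\emph{Proof of part (a).}
Let $\cL^R$ be the contribution of $\sum_{\mu\leq R}\Phi^\mu$ to \eqref{Ldot}. For $T_0\leq\min\{1,T\}$, Proposition~\ref{prop:main} gives
\begin{equation}\label{short}
\E\sup_{t\leq T_0\wedge\sigma_1}\big(|\cL_t|+|\cL_t^R|\big)\leq C\sqrt{T_0}\,,\qquad\E\sup_{t\leq T_0\wedge\sigma_\lambda}|\cL_t-\cL_t^R|\leq C_\lambda\big(R^{-\kappa}+N^{-1}\big)\,.
\end{equation}
In particular, $\PP(\sigma_1\leq T_0)\leq C\sqrt{T_0}$. Fix $R$. Up to an error which tends to zero in $L^2(f_t^{\otimes N})$,
$$\tfrac{\mathrm d}{\mathrm dt}\cL_t^R=-\sum_{0<|p|<R}\hat K(p)\cdot\xi_t(e_p\nabla_v\log f_t)\,\xi_t(e_{-p})\,.$$
Here the diagonal terms are negligible because $\int\nabla_vf\d v=0$. In both factors, replace $\xi_t(\psi)$ by the variable $\xi_0(\psi_0)$ of Lemma~\ref{lem:lin}, and call the time integral of the result $Q_N^R(t)$. All these factors are bounded in $L^4$ on $\{t\leq\sigma_\lambda\}$. By Lemma~\ref{lem:lin} and dominated convergence,
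\begin{equation}\label{Q}
\E\sup_{t\leq T_0\wedge\sigma_\lambda}|\cL_t^R-Q_N^R(t)|\to0\qquad\text{for every }\lambda\,.
\end{equation}
The central limit theorem in a Hilbert space applies to the finitely many factors, viewed as elements of $L^2(0,T_0)$. Hence $Q_N^R$ converges in law in $C[0,T_0]$ to a continuous quadratic function of a Gaussian vector. Let $q_R$ be the supremum norm of this limit.

For quadratic Gaussian chaos with values in a Banach space, the $L^2$ and $L^4$ norms are comparable up to a universal constant \cite[Section~3.2]{LT}. By the Paley--Zygmund inequality, $\PP(q_R\geq\frac12\|q_R\|_2)\geq c_0$ for a universal $c_0>0$. On the other hand, \eqref{short} and \eqref{Q} with $\lambda=1$ give $\PP(q_R>2)\leq2C\sqrt{T_0}$. Choose $T_0$ so small that this is less than $c_0$. Then $\|q_R\|_2\leq4$ for every $R$. For any $\lambda>2$, \eqref{short} and \eqref{Q} now yield
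$$\limsup_{N\to\infty}\PP(\sigma_\lambda\leq T_0)\leq\PP(q_R\geq\lambda-2)+C_\lambda R^{-\kappa}\leq\frac{16}{(\lambda-2)^2}+C_\lambda R^{-\kappa}\,.$$
Letting $R\to\infty$ proves (a) on $[0,T_0]$.

The same bound holds, with the same $T_0$, for the system started at time $s$ from $f_s^{\otimes N}$. The increment $\cL_t-\cL_s$ is the function of $Z(s)$ which serves as the likelihood ratio of that system. Hence \eqref{dom} gives
$$\limsup_N\PP\big(\sigma_{\lambda+\lambda'}\leq(s+T_0)\wedge T\big)\leq\limsup_N\PP(\sigma_\lambda\leq s)+\frac{16\,\mathrm e^\lambda}{(\lambda'-2)^2}\,.$$
Let $\lambda'\to\infty$ and then $\lambda\to\infty$. Finitely many such steps reach $T$.

\medskip
\noindent\emph{Proof of parts (b) and (c).}
Part (c) follows from (a) and Lemma~\ref{lem:lin}. For (b), put $u:=\min\{F_N(t)/f_t^{\otimes N},\mathrm e^\lambda\}$. This function is symmetric and has variance at most $\mathrm e^\lambda$ under $f_t^{\otimes N}$. Moreover, $\|F_N(t)-uf_t^{\otimes N}\|_{L^1}\leq\PP(\cL_t>\lambda)$. The centred conditional expectations of $u$ given $\lfloor N/k\rfloor$ disjoint groups of $k$ particles are projections onto mutually orthogonal subspaces, and they have equal norms. By Bessel's inequality,
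$$\big\|F_{N,k}(t)-f_t^{\otimes k}\big\|_{L^1}\leq2\,\PP(\sigma_\lambda\leq T)+\mathrm e^{\lambda/2}\lfloor N/k\rfloor^{-1/2}\,.$$
Let $N\to\infty$ and then $\lambda\to\infty$.\qed

\subsection{Proof of Theorem~\ref{thm:failure}}
The potential is built from stacks of thin gratings. The map from one grating to the next is a version of the standard map, and we use its accelerator modes \cite{Ch}. The notation in this subsection is independent of that of the previous proofs.

Let $\varrho\in C_c^\infty(-1,1)$ be even with $\int\varrho=3$. Let $q$ be smooth, even and $1$-periodic, with $q(\theta)=\theta^2/2$ for $|\theta|\leq\frac9{20}$. Define
$$W_\varepsilon(y):=\varepsilon\sum_{n\in\mathbb Z}\varrho\Big(\frac{y_1-n\varepsilon}{\varepsilon^2}\Big)\,q\Big(\frac{y_2}{\varepsilon^2}\Big)\,,\qquad y\in\R^d\,.$$
This even function is supported in the slabs $|y_1-n\varepsilon|\leq\varepsilon^2$, which fill a fraction $2\varepsilon$ of space. For fixed $\chi\in C_c^\infty$, we have $\|\chi W_\varepsilon\|_{L^2}=O(\varepsilon^{3/2})$ and $\|\chi W_\varepsilon\|_{H^1}=O(\varepsilon^{-1/2})$. Hence
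\begin{equation}\label{Wnorm}
\|\chi W_\varepsilon\|_{L^\infty}=O(\varepsilon)\,,\qquad\|\chi W_\varepsilon\|_{H^s}=O(\varepsilon^{\frac32-2s})\,,\quad0\leq s\leq1\,.
\end{equation}
Let $\mathbf e$ be the first unit vector.

\begin{lem}\label{lem:acc}
There are $t_*\in(0,1)$, $\delta\in(0,t_*/100)$ and sets $\mathcal T_\varepsilon\subset\R^{2d}$ whose indicator functions converge weakly-$*$ to $4\delta^2\,1_{|u-\mathbf e|\leq\delta}$ as $\varepsilon\to0$, such that the following holds for small $\varepsilon$. If
$$\dot y=u\,,\qquad\dot u=-\nabla W_\varepsilon(y)+p(t)\,,\qquad|p|\leq\delta\,,\quad|\dot p|\leq1\,,\qquad(y,u)(0)\in\mathcal T_\varepsilon\,,$$
then $|u-\mathbf e|\leq\frac1{50}$ on $[0,t_*]$ and $u_2(t_*)\geq t_*/2$.
\end{lem}
\begin{proof}
Put $s:=u_2/u_1$, $\beta:=3(1+s^2)/u_1^2$ and $\alpha:=(p_2-sp_1)/u_1^2$. Number the slabs $n=0,1,\dots$ in the order in which they are met, and let an index $n$ denote the value on entering slab $n$. Put $P_n:=s_n/\varepsilon$, and let $\theta_n$ be the value of $y_2/\varepsilon^2$ on the central plane of slab $n$. Let $\mathcal T_\varepsilon$ consist of the $(y,u)$ with $y$ outside the slabs and $|u-\mathbf e|\leq\delta$ for which the free trajectory has
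$$(\theta_0,P_0)\in(-\tfrac13,0)+[-\delta,\delta]^2+\mathbb Z^2\,.$$
The condition on $\theta_0$ equidistributes in $y_2$, and that on $P_0$ in $u_2$. This gives the stated limit.

Let $\tilde\theta_n$ be the representative of $\theta_n$ modulo $1$ closest to $0$. We argue by induction as long as $|u-\mathbf e|\leq\frac1{50}$ and $|\tilde\theta_n|\leq\frac25$. All constants below are independent of $\delta$ and $t_*$. Crossing a slab takes time $O(\varepsilon^2)$ and changes $u$ by $O(\varepsilon)$. At signed distance $r\varepsilon^2$ from the central plane, $|r|\leq1$, we thus have $y_2/\varepsilon^2=\theta_n+s_nr+O(\varepsilon)$. This lies in the region where $q$ is quadratic. Since $\varrho$ is even, the crossing changes $u_2$ by
$$\Delta u_2=-\frac\varepsilon{u_1}\int\varrho(r)(\tilde\theta_n+s_nr)\d r+O(\varepsilon^2)=-\frac{3\varepsilon\tilde\theta_n}{u_1}+O(\varepsilon^2)\,.$$
The energy balance gives $u_1\Delta u_1+u_2\Delta u_2=O(\varepsilon^2)$, so $\Delta s=-\varepsilon\beta_n\tilde\theta_n+O(\varepsilon^2)$. Between the slabs, $\mathrm ds/\mathrm dy_1=\alpha$. From one slab to the next, $u$, $\alpha$ and $\beta$ vary by $O(\varepsilon)$. Therefore
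$$P_{n+1}=P_n-\beta_n\tilde\theta_n+\alpha_n+O(\varepsilon)\,,\qquad\theta_{n+1}=\theta_n+P_n-\beta_n\tilde\theta_n+\tfrac12\alpha_n+O(\varepsilon)\,.$$
Let $m$ be the integer closest to $P_0$, and define the deviations
$$a_n:=\tilde\theta_n+\frac{1-\alpha_n}{\beta_n}\,,\qquad c_n:=P_n-m-n-\frac{\alpha_n}2\,.$$
As long as these are small, the recursion becomes
$$c_{n+1}=c_n-\beta_na_n+O(\varepsilon)\,,\qquad a_{n+1}=a_n+c_n-\beta_na_n+O(\varepsilon)\,.$$
Its linear part preserves the quadratic form $\beta_na^2-\beta_nac+c^2$. This form is uniformly positive definite, since $\beta_n\in[2.8,3.2]$. Its square root at $(a_n,c_n)$ therefore grows by at most $O(\varepsilon)$ per step, and it is initially $O(\delta+\varepsilon)$. Hence
$$|a_n|+|c_n|+|u-\mathbf e|\leq C\big(\delta+(n+1)\varepsilon\big)\,.$$
For small $t_*$ and $\delta$, this closes the induction for all $n\leq2t_*/\varepsilon$, and thus up to time $t_*$. By then at least $0.9\,t_*/\varepsilon$ slabs have been crossed. Since $s_n=s_0+n\varepsilon+O(\varepsilon)$, we obtain $u_2(t_*)\geq t_*/2$.
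\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:failure}. Step 1: The system.}
Let $\chi$ be smooth, even, supported in $\{1<|y|<4\}$ and equal to $1$ on $\{\frac32\leq|y|\leq\frac72\}$. Let $\nu\in(0,\frac18)$ and $\eta\in(0,\frac12)$ be fixed later. Put
$$U:=\sum_{m\geq2}U_m\,,\qquad U_m(x):=\frac{N_m-1}2\,\chi\Big(\frac x{r_m}\Big)\,W_{\varepsilon_m}\Big(\frac x{\nu r_m}\Big)\,,\qquad r_m:=N_m^{-1/d}\,.$$
The parameters are chosen inductively, starting from $r_1:=\frac1{100}$. Write $U_{<m}$ for the sum of the earlier terms. First take $N_m$ so large that $r_m\leq r_{m-1}/4$ and $r_m\|U_{<m}\|_{C^2}\leq1/m$. Then use \eqref{Wnorm} to find $\varepsilon_m\leq1/m$ with
$$\|U_m\|_{L^\infty}+\|U_m\|_{H^{3/4-1/m}}\leq2^{-m}\,.$$
The supports of the $U_m$ are disjoint, and $U$ has the stated regularity.

Let $g_1$ be a smooth even probability density supported in the two balls $B(\pm\mathbf e/2,\delta/2)$. Let $g_2$ be the probability density proportional to $\mathrm e^{-\langle v\rangle}$, and put $f:=(1-\eta)g_1+\eta g_2$. Then $E=0$, and A2 holds.

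As $|U|\leq1$, conservation of energy gives $|V(t)|^2\leq|V(0)|^2+2N$. Hence a solution can only end in a collision. For fixed $N$ and bounded energy, a colliding trajectory spends a time at least proportional to $r$ in the $r$-neighbourhood of the collision set, for all small $r$. This neighbourhood has volume $O(r^d)$. By Liouville's theorem, the data for which this happens in a bounded time have measure $O(r^{d-1})$. Collisions thus have probability zero.

From now on, $N=N_m$ and $r=r_m$. With probability tending to $1$,
\begin{equation}\label{energy}
\sup_t|V(t)|^2\leq C_0N\,,
\end{equation}
where $C_0$ does not depend on $\nu$ or $\eta$.

\medskip
\emph{Step 2: Trapped pairs are deflected.} Call $(i,j)$ \emph{trapped} in a configuration if
\begin{itemize}
\item $2r\leq|x_i-x_j|\leq3r$, and no third particle lies in $B(x_i,40r)$;
\item $v_i\in B(\mathbf e/2,\delta/2)$, $v_j\in B(-\mathbf e/2,\delta/2)$, and $\big((x_i-x_j)/(\nu r),\,v_i-v_j\big)\in\mathcal T_{\varepsilon_m}$.
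\end{itemize}
Let $\mathcal N(Z)\leq N$ be the number of trapped pairs. The balls $B(x_i,20r)$ of different trapped pairs are disjoint. Since $Nr^d=1$, Lemma~\ref{lem:acc} shows that
\begin{equation}\label{count}
\int\mathcal Nf^{\otimes N}\geq c_1N\qquad\text{for large }m\,,
\end{equation}
with $c_1\in(0,1)$ independent of $\nu$ and $\eta$.

Put $t_m:=\nu rt_*$ and assume \eqref{energy}. Let $(i,j)$ be trapped at time $t$. Call this pair \emph{disturbed} if a third particle enters $B(x_i(t),10r)$ during $[t,t+t_m]$. Such a particle accumulates $\int|v|^2\geq(10r)^2/t_m$ inside $B(x_i(t),20r)$. By \eqref{energy}, at most $C_0\nu^2N$ trapped pairs are disturbed. We fix $\nu$ with $C_0\nu^2\leq c_1/2$, and $\eta:=c_1/8$.

Consider an undisturbed pair. As long as its speeds are at most $2$, the relative position remains in the region where $\chi(\cdot/r)=1$, and all other particles remain at distance more than $4r$. The rescaled relative position $y(t'):=(x_i-x_j)(t+\nu rt')/(\nu r)$ then solves the equation of Lemma~\ref{lem:acc}, where $p$ comes only from $U_{<m}$. By \eqref{energy},
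$$|p|+|\dot p|\leq Cr\|U_{<m}\|_{C^2}\leq C/m\,.$$
The velocity of the centre of mass of the pair also changes by at most $C/m$. By Lemma~\ref{lem:acc} and continuity, the speeds therefore stay below $2$, and the second component of $v_i(t+t_m)$ is at least $t_*/5$.

Choose a continuous $\psi(v)\in[0,1]$ which equals $1$ if the second component of $v$ is at least $t_*/5$ and vanishes on the support of $g_1$. Then $\int\psi f\leq\eta$, and we have shown that, uniformly in $t$,
\begin{equation}\label{deflect}
\int\psi\,F_{N,1}(t+t_m)\geq N^{-1}\E\,\mathcal N(Z(t))-\tfrac12c_1-o(1)\,.
\end{equation}

\emph{Step 3: Conclusion.} Suppose that $F_{N,1}\to f$ weakly on $[0,T]\times\T^d\times\R^d$. Since the flow preserves volume, the relative entropy of $F_N(t)$ with respect to $f^{\otimes N}$ equals
$$H(t)=N\int(\log f)\big(f-F_{N,1}(t)\big)\,.$$
We have $|\log f|\ls\langle v\rangle$, and the second moments of $F_{N,1}$ are bounded. Hence $N^{-1}\int_0^TH\d t\to0$.

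Because trapped pairs are separated from one another, moving one particle changes $\mathcal N$ by at most a constant depending on $d$. The bounded differences inequality \cite[Theorem~6.2]{BLM} shows that $\mathcal N$ is sub-Gaussian under $f^{\otimes N}$, with variance parameter $\ls N$. By the variational formula for the entropy and \eqref{count},
$$\E\,\mathcal N(Z(t))\geq c_1N-C\sqrt{NH(t)}\,.$$
Integrating \eqref{deflect} over $t\in[0,T/2]$, we obtain
$$\tfrac14c_1T\leq\lim_{m\to\infty}\int_0^T\!\!\int\psi\,F_{N_m,1}(t)\d t\leq\eta T=\tfrac18c_1T\,,$$
which is a contradiction.\qed

\end{document}
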